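# Distance-Constrained Vehicle Routing Is Almost as Hard as Set Cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distance-constrained vehicle routing problem asks for the fewest routes of length at most $D$ that start at a depot and together visit $n$ clients in a metric space. Whether it has a constant-factor approximation is a long-standing open problem. We show that it does not, unless P = NP. It is NP-hard to approximate within $(\log n)^{1-\varepsilon}$ for every $\varepsilon>0$, so the greedy set-cover algorithm is nearly optimal. We also show that the configuration LP has integrality gap $\Theta(\log n)$. For integer distances we give an $O((\log\log D)^2)$-approximation, improving on $O(\log D/\log\log D)$, and prove hardness $(\log\log D)^{1-o(1)}$.

## 1. Introduction

An instance of the *distance-constrained vehicle routing problem* (DVRP) consists of a depot $r$, a set $V$ of $n$ clients, a symmetric metric $c$ on $V\cup\{r\}$, and a bound $D$. We write $\rho_v=c(r,v)$ and assume $\rho_v\le D$ for all $v$. A *route* is a path that starts at $r$ and has length at most $D$. The goal is to cover $V$ by the minimum number, OPT, of routes. The *configuration LP* has one variable for each route:

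$$\mathrm{LP}=\min\Big\{\sum_P x_P:\ \sum_{P\ni v}x_P\ge1\ \ \forall v\in V,\ \ x\ge0\Big\}.$$

Numbers are encoded in binary. Whenever a ratio is stated in terms of $D$, the distances and $D$ are integers.

DVRP is often stated with closed tours. A route closes to a tour of length at most $2D$, and any such tour splits into two routes. Theorems 1–3 below therefore hold for both versions.

### Previous results

Capacity, regret and length are three basic constraints on a vehicle's route. The first two admit constant-factor approximations. Recently, Zhao and Xiao [ZX] used matroid parity to obtain ratio 2 for splittable capacitated routing and ratio 4 for regret-bounded routing.

The length constraint has been studied since [LDN, LSD]. The best known results are these.

- Nagarajan and Ravi [NR] obtained ratio $O(\log\min\{n,D\})$. The $O(\log n)$ bound is greedy set cover with an orienteering subroutine. They also find $O(\log(1/\varepsilon))\cdot\mathrm{OPT}$ routes if the length bound is relaxed to $(1+\varepsilon)D$.
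- Friggstad and Swamy [FS] obtained ratio $O(\min\{\mathrm{OPT},\ \log D/\log\log D\})$, and the same bound on the integrality gap. They describe a constant-factor approximation as a long-standing open problem.
- Constant ratios are known on trees [NR, DMZ].
- A ratio below 2 is NP-hard, since it is NP-hard to decide whether one route suffices. To our knowledge, no superconstant hardness or integrality gap was known.

### New results

**Theorem 1.**

(a) For every $\varepsilon>0$, it is NP-hard to approximate DVRP within $(\log n)^{1-\varepsilon}$.

(b) Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(\nu^{O(\log\log\nu)})$, where $\nu$ is the input length, no polynomial-time algorithm has ratio $o(\log n/(\log\log n)^2)$.

(c) There is $c_0>0$ such that, for every sufficiently large constant $D_0$, it is NP-hard to approximate integer instances with $D\le D_0$ within
$$c_0\,\frac{\log\log D_0}{(\log\log\log D_0)^2}.$$

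**Theorem 2.** The worst-case integrality gap of the configuration LP is $\Theta(\log n)$. As a function of $D$, it is $\Omega(\log\log D)$.

**Theorem 3.** In polynomial time one can cover $V$ by $O((\log\log D)^2)\cdot\mathrm{LP}$ routes. For $0<\varepsilon\le1/4$, one can also cover $V$ by $O((\log\log(1/\varepsilon))^2)\cdot\mathrm{LP}$ paths from $r$ of length at most $(1+\varepsilon)D$.

Thus, if P ≠ NP, the best achievable ratio is $(\log n)^{1-o(1)}$ in terms of $n$ and $(\log\log D)^{\Theta(1)}$ in terms of $D$. Parts (a) and (b) of Theorem 1 use very large distances, which Theorem 3 shows to be necessary. Part (c) rules out a constant ratio even when distances are written in unary.

The proof of Theorem 3 adapts the two-spanning-tree construction of [ZX]. As a by-product, it improves their ratio for regret-bounded routing from 4 to 3.

### The idea of the lower bounds

Read a route backwards. A vehicle that starts at $v$ may spend $D-\rho_v$ on detours. We build a layered graph in which this allowance grows geometrically towards the depot, so vehicles that start later are far more mobile than earlier ones.

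If vehicles start at a steady rate, then at any moment there are many old, nearly immobile vehicles and few young, mobile ones. An averaging argument shows that every solution has such a moment. This splits the single budget on the number of vehicles into many separate budgets (Section 3).

Expansion then gives the integrality gap (Section 4). A stronger mixing argument lets the separate budgets encode a hitting-set problem for walks in a digraph (Section 5), and we show that this problem is hard (Section 6).

The hierarchy of mobilities was inspired by the integrality gap example of Gupta, Kumar and Panigrahi for weighted $k$-server [GKP].

## 2. Tools

The *density* of a subset is its size divided by the size of the ground set. Norms and inner products use the uniform probability measure.

**Expanders.** Given $N\ge1$ and $0<\lambda\le1/2$, one can construct in time $\mathrm{poly}(N/\lambda)$ a $d$-regular multigraph on $N$ vertices, with $d=\lambda^{-O(1)}$ independent of $N$, such that
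$$\|\bar f-\mathbb Ef\|_2\le\lambda\|f-\mathbb Ef\|_2\tag{1}$$
for every real function $f$ on the vertices. Here $\bar f(v)$ is the average of $f$ over the neighbours of $v$. We call such a graph a $\lambda$-expander. It is obtained by adding loops to a constant-degree expander (see, e.g., [Di]) and taking a power.

**Constraint satisfaction.** A *CSP* $\Psi$ is a bipartite multigraph without isolated vertices. Its vertices are *variables*. Each edge is a *constraint* and carries a set of satisfying pairs in $\Sigma\times\Sigma$. We write $|\Psi|$ for the number of constraints and $\sigma=|\Sigma|\ge2$. The *value* of $\Psi$ is the largest fraction of constraints satisfied by an assignment. A *projection game* is a CSP in which, for every constraint, the first label is compatible with at most one second label.

A reduction from 3SAT has *soundness* $\delta$ if satisfiable formulas give value 1 and unsatisfiable ones give value at most $\delta$. For formulas of size $\nu$ we use the following results.

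- **(P1)** [AS, ALMSS, Raz] For $0<\delta\le1/2$, there is a reduction with soundness $\delta$, alphabet size $\delta^{-O(1)}$ and running time $\nu^{O(\log(1/\delta))}$.
- **(P2)** [MR] There is a constant $c_1\ge1$ such that, for $1/\log\nu\le\eta\le1/2$, there is a reduction to projection games with soundness $\eta$, $\mathrm{poly}(\nu)$ constraints and $\log\sigma\le\eta^{-c_1}$. It runs in time $\mathrm{poly}(\nu,\sigma)$.
- **(P3)** [DS] If a projection game has value at most $\eta$, then its $k$-fold parallel repetition has value at most $(4\eta)^{k/4}$. Repetition preserves value 1, and raises $|\Psi|$ and $\sigma$ to the $k$th power.

## 3. Cell systems and their realization by routing

A *cell system* with integer parameters $m,K\ge2$ and $N\ge1$ consists of the following.

- A set $X$ of $Nm^{K-1}$ *points*.
- A rooted tree whose root is at level 1 and whose leaves are all at level $K$.
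- For each node, a partition of $X$ into *cells*. The cells of the root are singletons. Each cell of any other node is a union of exactly $m$ cells of its parent.
- For each leaf $w$, a set $X_w\subseteq X$ of *demanded* points.

A node at level $k$ thus has $|X|m^{1-k}=Nm^{K-k}$ cells.

A *selection* chooses some cells at each node. Its *density* is the maximum, over all nodes, of the fraction of cells chosen. A demand $x\in X_w$ is *covered at* a node $u$ on the path from the root to $w$ if $x$ lies in a cell selected at $u$. A *cover* is a selection that covers every demand. Let $\beta^*$ be the minimum density of a cover.

**Lemma 4.** From a cell system with $M$ leaves one can construct, in time $\mathrm{poly}(M|X|)$, an integer DVRP instance with
$$n\le4m^{K-1}M|X|,\qquad \log D\le(m^KM)^{O(1)},$$
that has the following properties.

(a) $\mathrm{OPT}\ge\beta^*|X|$.

(b) Suppose a selection of density at most $\beta$, with $\beta N$ an integer, covers every demand at $s$ or more nodes. Then there is a multiset of at most $4\beta|X|$ routes such that each client lies on at least $s$ of them.

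**Proof.** *Construction.* Put $a_k=2m^{K-k}$ for $1\le k\le K$, and $a_{K+1}=0$. Define
$$J=2a_1,\qquad T=2MJ,\qquad \Lambda=2Tm^{K-1},\qquad D=\Lambda^{T+1},\qquad \kappa_i=2\Lambda^{2M(i-1)}.$$

The graph has *layers* $X\times\{t\}$ for $t=1,\dots,T$. We identify every $(x,T+1)$ with the depot. A *vertical* edge of length $\Lambda^{t+1}-\Lambda^t$ joins $(x,t)$ to $(x,t+1)$.

Divide the layers into $J$ consecutive *epochs* of $2M$ layers each. Order the leaves depth-first. Within each epoch, each leaf in turn receives two layers: a *transfer layer* and then a *service layer*. For a leaf $w$, let $w_k$ be its ancestor at level $k$, with $w_K=w$. Let $f(w)$ be the least $k$ such that $w$ is the first leaf below $w_k$.

Epoch $j$ is *active* if $j\ge a_1$. Only active epochs contain clients or further edges. A *$k$-edge* of epoch $j$ is a *horizontal* edge, inside one layer, of length $\kappa_{j-a_k+1}$. In each active epoch and for each leaf $w$:

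- join every two points of the transfer layer of $w$ by an $f(w)$-edge;
- for each $k$, join two points of the service layer of $w$ by a $k$-edge if they lie in the same cell of $w_k$;
- make the copy of $X_w$ in the service layer of $w$ a set of clients.

The metric is the shortest-path metric restricted to the clients and the depot. The stated size bounds follow from the definitions.

*Feasible walks.* Reversing a route and expanding its edges gives a walk in the graph that ends at the depot. Conversely, any such walk of length at most $D$ can be reversed and shortcut to a route through the same clients.

A walk that steps from layer $t+1$ down to layer $t$ has length at least
$$(\Lambda^{t+1}-\Lambda^t)+(D-\Lambda^t)>D.$$
So a walk from layer $t$ to the depot is feasible exactly when it never steps down and its horizontal edges have total length at most $\Lambda^t$.

If a walk starts in epoch $i$, its *age* in epoch $j\ge i$ is $j-i+1$. Its horizontal allowance is at most $\Lambda^{2Mi}<\kappa_{i+1}$. Hence
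$$\text{a feasible walk can use a }k\text{-edge only when its age is at most }a_k.\tag{2}$$

*Proof of (a).* If there are no clients, then $\beta^*=0$. Otherwise take $G=\mathrm{OPT}\ge1$ feasible walks that visit all clients, and let $G_i$ of them start in epoch $i$. Choose $j\in\{0,\dots,J\}$ minimizing
$$\Phi(j)=G_1+\dots+G_j-jG/a_1.$$
Then $-jG/a_1\le\Phi(j)\le\Phi(J)=-G$. So $j\ge a_1$, and epoch $j$ is active. Since $\Phi(j)\le\Phi(j-a_k)$, the number of walks whose age in epoch $j$ lies in $[1,a_k]$ is at most $a_kG/a_1=Gm^{1-k}$.

Consider the walks that start in epoch $j$ or earlier. The *rank* of such a walk is the largest $k$ for which its age in epoch $j$ is at most $a_k$. If there is no such $k$, its rank is 1. At most $Gm^{1-k}$ walks have rank $k$. By (2), a walk of rank $k$ uses no $k'$-edge of epoch $j$ with $k'>k$.

Fix a node $u$ at level $k$. Consider the layers of epoch $j$ from the service layer of the first leaf below $u$ through the service layer of the last leaf below $u$. Each transfer layer in this range belongs to a leaf $w$ with $f(w)>k$. Each $k'$-edge with $k'\le k$ in a service layer of this range stays inside a cell of $u$. Therefore all points that a rank-$k$ walk visits in this range lie in one cell of $u$.

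Select that cell at $u$, for every rank-$k$ walk that meets the range. Doing this at all nodes gives a selection of density at most $G/|X|$. For each demand $x\in X_w$, the corresponding client of epoch $j$ is visited by a walk of some rank $k$, so the demand is covered at $w_k$. Hence $\beta^*\le G/|X|$.

*Proof of (b).* Start $\beta N$ walks in the first layer of each epoch. This gives $J\beta N=4\beta|X|$ walks.

In an active epoch, let *team $k$* consist of the walks whose age lies in $(a_{k+1},a_k]$. It has $\beta N(a_k-a_{k+1})\ge\beta Nm^{K-k}$ members. This is at least the number of cells selected at any node of level $k$.

In the transfer layer of $w$, for each $k\ge f(w)$, move distinct members of team $k$ to the selected cells of $w_k$. Teams with $k<f(w)$ keep their cells, because $w_k$ has not changed since the previous leaf. In the service layer, each assigned member of team $k$ visits all points of its cell along $k$-edges. A demand covered at $s$ nodes is then visited by $s$ different teams.

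A walk that starts in epoch $i$ uses at most $m^{K-1}$ horizontal edges per layer, each of length at most $\kappa_i$. Their total length is at most $Tm^{K-1}\kappa_i=\Lambda^{2M(i-1)+1}$, which is the walk's allowance. ∎

## 4. The integrality gap

**Proof of Theorem 2.** The upper bound $1+\ln n$ holds for every set-cover LP.

For the lower bound, take $m=2$ and $N=1$, and demand every point at every leaf. We build the tree downwards. At a node with $2h$ cells, split the cells into two halves and identify each half with the vertices of a $d$-regular $\frac14$-expander on $h$ vertices. The expander's adjacency matrix defines a $d$-regular bipartite multigraph between the halves. Decompose it into $d$ perfect matchings. Each matching defines one child, whose cells are the unions of matched pairs.

Fix a selection of density at most $1/8$. Call a cell of a node $u$ *dead* if each of its points lies in a cell selected at $u$ or at an ancestor of $u$. We find a path from the root to a leaf along which at most $1/4$ of the cells are dead.

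This holds at the root. Suppose it holds at $u$, and let $\alpha,\alpha'$ be the dead fractions in the two halves. Then $\alpha+\alpha'\le1/2$. By (1) and Cauchy–Schwarz, the fraction of edges with two dead ends is at most
$$\alpha\alpha'+\tfrac14\sqrt{\alpha\alpha'}\le\tfrac18.$$
So in some matching at most $1/8$ of the pairs consist of two dead cells. A cell of the corresponding child is dead only if it is such a pair or is selected. Thus at most $1/4$ of that child's cells are dead.

The leaf we reach has one cell, which is therefore not dead. Hence $\beta^*>1/8$, and Lemma 4(a) gives $\mathrm{OPT}>|X|/8$.

Selecting all cells covers every demand at $K$ nodes. Giving weight $1/K$ to each route of Lemma 4(b) shows that $\mathrm{LP}\le4|X|/K$. The gap therefore exceeds $K/32$. Since $M=d^{K-1}$ with $d$ constant, both $n$ and $\log D$ are $2^{O(K)}$. ∎

## 5. Encoding a hitting-set problem

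Throughout Sections 5 and 6, let $\gamma=1/128$.

Let $H$ be a digraph on a vertex set $\Omega$, with loops allowed. Let $\mathcal W$ be a family of walks $(v_1,\dots,v_K)$ in $H$. Call $\mathcal W$ *evasive* if, for all sets $B_1,\dots,B_K\subseteq\Omega$ of density at most $\gamma$, some walk in $\mathcal W$ has $v_k\notin B_k$ for every $k$.

We need a standard sampling property of lines whose directions form a small-bias set (cf. [BSVW]).

**Lemma 5.** Let $p$ be prime, and let $A\subseteq\mathbb F_p^d$ have density $\mu\ge1/2$. Choose $z\in\mathbb F_p$ uniformly, and then a uniform line with direction $e_z=(1,z,\dots,z^{d-1})$. The line misses $A$ with probability at most $d/p$.

**Proof.** Let $\mu'$ be the density of $A$ on the line. Averaging along $e_z$ keeps exactly the Fourier coefficients $\xi$ with $\xi\cdot e_z=0$. For $\xi\ne0$, this equation has at most $d-1$ solutions $z$. By Parseval's identity,
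$$\mathbb E(\mu'-\mu)^2=\sum_{\xi\ne0}|\widehat{1_A}(\xi)|^2\Pr_z[\xi\cdot e_z=0]\le\mu(1-\mu)\frac dp.$$
Chebyshev's inequality gives $\Pr[\mu'=0]\le\frac{1-\mu}{\mu}\cdot\frac dp\le\frac dp$. ∎

**Lemma 6.** Suppose $|\Omega|=N$ and all in-degrees and out-degrees of $H$ are at most $\Delta$. For a prime $p=O(K\Delta^2)$, one can construct in time $\mathrm{poly}(Np^K)$ a cell system with parameters $m=p^2$, $K$, $N$ and with $p^{K-1}$ leaves, such that:

(a) if $S\subseteq\Omega$ meets every walk in $\mathcal W$, then there is a cover of density $|S|/N$;

(b) if $\mathcal W$ is evasive, then $\beta^*>\gamma/4$.

**Proof.** *Construction.* Choose a prime $p$ between $16K\Delta^2/\gamma$ and twice that number. Fix a map $\chi:\mathbb F_p\to\{1,\dots,\Delta\}$ whose fibres all have density at least $1/(2\Delta)$.

View the arcs of $H$ as a bipartite graph on two copies of $\Omega$. By König's theorem, they split into $\Delta$ matchings. Extend these to permutations $\pi_1,\dots,\pi_\Delta$ of $\Omega$. Then every arc has the form $(v,\pi_\ell(v))$.

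Let $I_k=\mathbb F_p^{2(K-k)}$, so that $I_K$ has one element. For $k<K$, $z\in\mathbb F_p$ and $d=2(K-k)$, define
$$g_z:I_k\to\mathbb F_p\times I_{k+1},\qquad g_z(i)=(i_2-zi_1,\ \dots,\ i_d-zi_{d-1}).$$
This map is onto, and its fibres are the lines with direction $e_z$. Next define $\varphi_z:\Omega\times I_k\to\Omega\times I_{k+1}$ by
$$\varphi_z(v,i)=(\pi_{\chi(s)}(v),\,i'),\qquad\text{where }(s,i')=g_z(i).$$
Each $(v',i')$ has exactly $p^2$ preimages, namely $p$ for each value of $s$.

Set $X=\Omega\times I_1$. The nodes at level $k$ are the sequences $(z_1,\dots,z_{k-1})\in\mathbb F_p^{k-1}$, and a child extends its parent by one term. The cells of such a node are the fibres of $\varphi_{z_{k-1}}\circ\dots\circ\varphi_{z_1}$. We name each cell by its image in $\Omega\times I_k$.

Along the path from the root to a node at level $k$, a point lies in cells named $(v_1,i^1),\dots,(v_k,i^k)$. We call $(v_1,\dots,v_k)$ its *trace* at that node. A leaf demands exactly the points whose trace lies in $\mathcal W$.

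*Proof of (a).* At every node, select the cells $(v,i)$ with $v\in S$.

*Proof of (b).* Fix a selection of density at most $\gamma/4$. We construct a path $u_1,\dots,u_K$ from the root to a leaf, together with sets $L_k\subseteq\Omega\times I_k$ of density at least $1-\gamma/2$. Given $L_k$, define
$$A_k(v)=\{i:(v,i)\in L_k\},\qquad B_k=\{v:\ A_k(v)\text{ has density less than }1/2\}.$$
By Markov's inequality, $B_k$ has density at most $\gamma$. We maintain this invariant:

> Let $(v,i)\in L_k$. Let $(v_1,\dots,v_k)$ be any walk in $H$ with $v_k=v$ and $v_j\notin B_j$ for all $j<k$. Then the cell $(v,i)$ of $u_k$ contains a point with this trace that lies in no cell selected at $u_1,\dots,u_k$.

Let $L_1$ be the set of unselected cells of the root. The invariant holds for $k=1$.

Suppose $u_k$ and $L_k$ have been constructed, with $k<K$. Say that $z$ *spoils* $(v',i')\in\Omega\times I_{k+1}$ *through* $\ell$ if the vertex $v=\pi_\ell^{-1}(v')$ is not in $B_k$ and no $i\in A_k(v)$ satisfies $\varphi_z(v,i)=(v',i')$.

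Fix $v'$ and $\ell$ with $v\notin B_k$. If $z$ spoils $(v',i')$ through $\ell$, then every line $g_z^{-1}(s,i')$ with $\chi(s)=\ell$ misses $A_k(v)$. For independent uniform $z,s,i'$, the line $g_z^{-1}(s,i')$ has the distribution in Lemma 5. Therefore
$$\frac1{2\Delta}\,\Pr_{z,i'}\big[z\text{ spoils }(v',i')\text{ through }\ell\big]\le\frac{2K}p.$$
Sum over $\ell$ and average over $v'$. The expected fraction of spoiled pairs is at most $4K\Delta^2/p\le\gamma/4$.

Choose a value $z$ that spoils at most a $\gamma/4$ fraction, and let $u_{k+1}$ be the corresponding child of $u_k$. Let $L_{k+1}$ consist of its cells that are neither spoiled nor selected. This set has density at least $1-\gamma/2$.

To check the invariant, take $(v_{k+1},i')\in L_{k+1}$ and a walk $(v_1,\dots,v_{k+1})$ with $v_j\notin B_j$ for $j\le k$. Then $v_{k+1}=\pi_\ell(v_k)$ for some $\ell$. Since $(v_{k+1},i')$ is not spoiled, it contains a cell $(v_k,i)\in L_k$. The invariant for that cell supplies a point with trace $(v_1,\dots,v_k)$ that lies in no cell selected so far. At $u_{k+1}$, this point has the required trace and its cell is not selected.

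Finally, since $\mathcal W$ is evasive, some walk in $\mathcal W$ has $v_k\notin B_k$ for all $k$. In particular, $A_K(v_K)$ is nonempty. The invariant now gives an uncovered demand at the leaf $u_K$. So the selection is not a cover. ∎

## 6. Hardness of approximation

### 6.1 Making the CSP regular

We use the usual degree reduction by expanders (cf. [Di, MR]).

**Lemma 7.** Given a CSP $\Psi$ and $0<\delta\le1/2$, one can construct in time $\mathrm{poly}(|\Psi|,\sigma,1/\delta)$ a regular CSP with $2|\Psi|$ variables, the same alphabet, and degree $(\sigma/\delta)^{O(1)}$. It is satisfiable if $\Psi$ is, and its value exceeds that of $\Psi$ by at most $\delta$.

**Proof.** Replace each variable $y$ by copies $(y,e)$, one for each incident constraint $e$. Put a $d$-regular $\lambda$-expander on these copies, with $\lambda=\delta/\sqrt\sigma$. For each constraint $e=yy'$, impose its relation between every expander neighbour of $(y,e)$ and every expander neighbour of $(y',e)$, with multiplicities. These are the only constraints. Every copy has degree $d^2$, and satisfiability is preserved.

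Fix an assignment to the copies. Let $\mu_y$ be the distribution of labels on all copies of $y$, and $\mu_{y,e}$ the distribution on the neighbours of $(y,e)$. By (1) and Cauchy–Schwarz,
$$\mathbb E_{e\ni y}\sum_a|\mu_{y,e}(a)-\mu_y(a)|\le\lambda\sum_a\sqrt{\mu_y(a)}\le\delta.$$
So the total variation distance between $\mu_{y,e}\times\mu_{y',e}$ and $\mu_y\times\mu_{y'}$ is at most $\delta$ on average over $e=yy'$. Labelling each $y$ independently from $\mu_y$ therefore loses at most $\delta$ in expected value. ∎

### 6.2 From a CSP to walks

The next reduction uses list decoding, as in Lund and Yannakakis [LY]. It must also produce short walks in a digraph of small degree, and it must tolerate a different forbidden set at each step.

**Lemma 8.** Let $\Psi$ be a $d$-regular CSP with variable set $Y$. Let $q\ge2$ be a power of two, and put $K=8\lceil2q\ln(2\sigma)\rceil$. There are a digraph $H$ and a family $\mathcal W$ of $K$-vertex walks in $H$ such that:

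(a) if $\Psi$ is satisfiable, then some vertex set of density $1/q$ meets every walk in $\mathcal W$;

(b) if $\Psi$ has value less than $1/(512q^2K^2)$, then $\mathcal W$ is evasive.

The digraph has $N\le4|Y|(q\sigma)^2$ vertices and degrees at most $\Delta=(dq\sigma)^{O(1)}$. The construction takes time $\mathrm{poly}(N\Delta^K)$.

**Proof.** *Construction.* Let $\mathcal H$ be a pairwise independent family of at most $4(q\sigma)^2$ maps $h:\Sigma\to\{0,\dots,q-1\}$ with uniform marginals. For example, embed $\Sigma$ in the smallest field of characteristic 2 with at least $\max\{q,\sigma\}$ elements, and take the first $\log_2q$ bits of each affine function.

Put a $(1/K)$-expander on $Y$. Let $U(y)$ consist of $y$, its expander neighbours and its neighbours in $\Psi$.

The vertex set of $H$ is $\Omega=Y\times\mathcal H$. There is an arc from $(y_1,h_1)$ to $(y_2,h_2)$ whenever $y_1,y_2\in U(y)$ for some $y$. The relation $y_1\in U(y)$ is symmetric, so the degrees are at most $|\mathcal H|\max_y|U(y)|^2\le(dq\sigma)^{O(1)}$.

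A vertex $(y,h)$ *hits* the label $a$ of $y$ if $h(a)=0$. A $K$-vertex walk belongs to $\mathcal W$ if there is a constraint $yy'$ with the following property: for each of its satisfying pairs $(a,a')$, some vertex of the walk hits the label $a$ of $y$ or the label $a'$ of $y'$.

*Proof of (a).* Given a satisfying assignment $(a_y)$, take $S=\{(y,h):h(a_y)=0\}$.

*Proof of (b).* Fix $B_1,\dots,B_K\subseteq\Omega$ of density at most $\gamma$. Let
$$A_{y,k}=\{h\in\mathcal H:(y,h)\notin B_k\}.$$
Call $y$ *open at step $k$* if $A_{y,k}$ has density at least $1/2$, and *closed* otherwise. At each step, at most a $2\gamma=1/64$ fraction of the variables is closed.

*Step 1: most variables are good.* Call $y$ *good* if it is closed at no more than $K/8$ steps and, at every step, it has an open expander neighbour.

By Markov's inequality, the first condition fails for at most $1/8$ of the variables. For the second, suppose the closed variables at step $k$ have density $\zeta\le1/64$. Applying (1) to their indicator shows that the fraction of variables with no open expander neighbour is at most $K^{-2}\zeta/(1-\zeta)$. Summed over the $K$ steps, this is less than $1/8$.

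Thus at most $1/4$ of the variables are not good. Since $\Psi$ is regular, at least half of the constraints have two good ends.

*Step 2: few labels are blocked.* Let $y$ be open at step $k$. Call a label $a$ *blocked* for $y$ at that step if
$$\Pr_{h\in\mathcal H}[\,h\in A_{y,k}\text{ and }h(a)=0\,]<\frac1{4q}.$$
The functions $\psi_a(h)=\mathbf 1[h(a)=0]-1/q$ are pairwise orthogonal and satisfy $\|\psi_a\|_2^2\le1/q$. A blocked label has $\langle1_{A_{y,k}},\psi_a\rangle<-1/(4q)$. By Bessel's inequality, at most $16q$ labels are blocked.

Let $T_y$ be the set of labels blocked for $y$ at some step where $y$ is open. Then $|T_y|\le16qK$.

Suppose every constraint $yy'$ with two good ends had a satisfying pair in $T_y\times T_{y'}$. Choosing labels uniformly from the nonempty sets $T_y$ would give expected value at least $\frac12(16qK)^{-2}$, contrary to the hypothesis. So we may fix a constraint $yy'$ that has two good ends and no satisfying pair in $T_y\times T_{y'}$.

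*Step 3: building the walk.* We use the first $K/2$ steps to hit all labels of $y$ outside $T_y$.

Consider a step $k\le K/2$ at which $y$ is open. Let $W$ be the set of labels outside $T_y$ that have not yet been hit. None of them is blocked, so by averaging some $h\in A_{y,k}$ vanishes on at least $|W|/(4q)$ of them. Set $v_k=(y,h)$. There are at least $K/4$ such steps, and $\sigma e^{-K/(16q)}<1$. Hence every label of $y$ outside $T_y$ is hit.

In the same way, use the steps $k>K/2$ at which $y'$ is open to hit all labels of $y'$ outside $T_{y'}$. At each remaining step $k$, take an open expander neighbour $y''$ of $y$ and any $h\in A_{y'',k}$, and set $v_k=(y'',h)$.

All variables used lie in $U(y)$, so $(v_1,\dots,v_K)$ is a walk in $H$. By construction, $v_k\notin B_k$ for all $k$. Every satisfying pair $(a,a')$ of the constraint has $a\notin T_y$ or $a'\notin T_{y'}$, so the walk lies in $\mathcal W$. ∎

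### 6.3 Combining the reductions

**Proposition 9.** Let $q$ be a sufficiently large power of two, and let $\Psi$ be a CSP with $\log\sigma\le q^{1/4}$. Put $Z=q\log^2(q\sigma)$. In time $\mathrm{poly}(|\Psi|\,2^Z)$ one can construct an integer DVRP instance and a number $\theta>0$ such that:

- $n\le|\Psi|\,2^{O(Z)}$ and $\log\log D=O(Z)$;
- if $\Psi$ is satisfiable, then $\mathrm{OPT}\le\theta$;
- if $\Psi$ has value at most $q^{-5}$, then $\mathrm{OPT}>q\theta/2048$.

**Proof.** Apply Lemma 7 with $\delta=q^{-5}$, and then Lemmas 8, 6 and 4 in that order. Set $\theta=4|X|/q$.

The parameters $d$, $\Delta$ and $p$ are all $(q\sigma)^{O(1)}$, and $K=O(q\log\sigma)$. Thus $p^K=2^{O(Z)}$, which gives the size and time bounds.

If $\Psi$ is satisfiable, Lemmas 8(a) and 6(a) give a cover of density $|S|/N=1/q$. Lemma 4(b) then gives $\mathrm{OPT}\le\theta$.

If $\Psi$ has value at most $q^{-5}$, the regular CSP has value at most $2q^{-5}$. Since $K=O(q^{5/4})$, this is below $1/(512q^2K^2)$ for large $q$. Lemmas 8(b) and 6(b) give $\beta^*>1/512$. Lemma 4(a) then gives $\mathrm{OPT}>|X|/512=q\theta/2048$. ∎

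**Proof of Theorem 1.** Start from a 3SAT formula of sufficiently large size $\nu$.

(a) Fix $0<\alpha<\min\{\varepsilon/2,\,1/4\}$. Let $q$ be the largest power of two not exceeding $(\log\nu)^{1/(1+2\alpha)}$. Apply (P2) with $\eta=q^{-\alpha/(2c_1)}$, and then (P3) with the constant $k=\lceil80c_1/\alpha\rceil$. This polynomial-time reduction has
$$\text{soundness}\ \le\ (4\eta)^{k/4}\le\eta^{k/8}\le q^{-5},\qquad \log\sigma\le kq^{\alpha/2}\le q^\alpha.$$
Hence $Z=O(q^{1+2\alpha})=O(\log\nu)$, and Proposition 9 runs in polynomial time. Since $\log n=O(\log\nu)$ and $1/(1+2\alpha)>1-\varepsilon$, the gap $q/2048$ exceeds $(\log n)^{1-\varepsilon}$.

(b) Apply (P1) with $\delta=q^{-5}$. Then $\sigma=q^{O(1)}$ and $Z=O(q\log^2q)$. Take $q=\Theta(\log\nu/\log\log\nu)$. The whole reduction runs in time $\nu^{O(\log\log\nu)}$, and $\log n=O(q\log^2q)$. So the gap is $\Omega(\log n/(\log\log n)^2)$.

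(c) Use the reduction of (b) with constant $q$. It runs in polynomial time, and $\log\log D\le Cq\log^2q$ for an absolute constant $C$. Choose the largest power of two $q$ with $Cq\log^2q\le\log\log D_0$. Then $D\le D_0$, and $q/2048$ has the claimed order. ∎

## 7. The algorithm

A *rooted path* is any path that starts at $r$. If it ends at $t$, its *regret* is
$$\mathrm{reg}(P)=c(P)-\rho_t=\sum_{(u,v)\in P}\big(\rho_u+c(u,v)-\rho_v\big).$$
Every term of the sum is nonnegative. Together with the triangle inequality, this shows that deleting clients from a path never increases its regret.

The next lemma adapts the construction of Zhao and Xiao [ZX]. We use two spanning trees that share their client edges, as they do, but we do not pair up the depot edges. Matroid intersection then replaces matroid parity, and the guarantee holds against fractional solutions.

**Lemma 10.** Let $U\subseteq V$ and $R>0$. Let $x\ge0$ be any weighting of rooted paths with $\sum_{P\ni v}x_P\ge1$ for all $v\in U$. In polynomial time, and without knowing $x$, one can cover $U$ by at most
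$$\sum_Px_P\Big(1+\frac{2\,\mathrm{reg}(P)}R\Big)$$
rooted paths in $U\cup\{r\}$, each of regret at most $R$.

**Proof.** By splitting weights and deleting clients, we may assume that the paths contain only clients of $U$, that each contains at least one, and that every client of $U$ is covered with weight exactly 1.

Take a ground set consisting of the edges on $U$, together with a *start* $s_v$ and an *end* $t_v$ for each $v\in U$. Give an edge $e$ weight $2c(e)$, a start $s_v$ weight $2\rho_v$, and an end $t_v$ weight $R-2\rho_v$.

Define two matroids. The first is the graphic matroid on the edges and starts, where $s_v$ stands for the edge $rv$, with the ends added as free elements. The second is defined in the same way with starts and ends exchanged. Call a set *admissible* if it gives a spanning tree of $U\cup\{r\}$ in both graphic matroids.

By Edmonds' matroid intersection theorem [Sch, Ch. 41], the convex hull of the admissible sets is the face of the intersection of the two matroid polytopes on which both trees have $|U|$ edges. A minimum-weight admissible set can be found in polynomial time.

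Represent a path by its edges on $U$, the start of its first client and the end of its last client. This set has weight $R+2\,\mathrm{reg}(P)$. Let $z$ be the $x$-weighted sum of the incidence vectors of these sets. Then $0\le z\le1$. For nonempty $W\subseteq U$, with $E[W]$ the set of edges inside $W$,
$$z(E[W])\le\sum_{P:\,P\cap W\ne\emptyset}x_P\big(|P\cap W|-1\big)\le|W|-1,$$
$$z(E[W])+\sum_{v\in W}z(s_v)\le\sum_Px_P|P\cap W|=|W|.$$
The second line is an equality for $W=U$. The same statements hold with ends in place of starts. So $z$ lies in the face, and the minimum weight $w^*$ of an admissible set satisfies
$$w^*\le\sum_Px_P\big(R+2\,\mathrm{reg}(P)\big).$$

In an admissible set, each component of the forest on $U$ has exactly one start $s_u$ and one end $t_v$. Add the edge $ru$ to the component to obtain a tree $F$. Double the edges of $F$ outside its $r$–$v$ path and shortcut. This gives a rooted path through the component that ends at $v$ and has regret at most $2c(F)-2\rho_v$. For an admissible set of minimum weight, the resulting paths $Q$ therefore satisfy $\sum_Q(R+\mathrm{reg}(Q))\le w^*$.

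Finally, split each $Q$ as in [FS]. Group its clients by the integer part of their prefix regret divided by $R$. Each group is a consecutive segment, and there are at most $1+\mathrm{reg}(Q)/R$ groups. Joining $r$ directly to the first client of each segment gives paths of regret at most $R$. Their total number is at most $w^*/R$. ∎

If every path in the support of $x$ has regret at most $R$, the bound is at most $3\sum_Px_P$. This is the 3-approximation for regret-bounded routing mentioned in the introduction. (The case $R=0$ is solvable exactly [FS].)

**Proof of Theorem 3.** The separation problem for the dual of the configuration LP is rooted orienteering, which has a constant-factor approximation [BCKLMM]. As in [FS], one can therefore compute in polynomial time a feasible solution $x$ with polynomial support and value $O(\mathrm{LP})$.

Fix a tolerance $\tau>0$. A client $v$ has *class* $i$ if
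$$2^i\tau\le D-\rho_v+\tau<2^{i+1}\tau.$$
All classes lie in $\{0,\dots,2^h-1\}$, where $h=\lceil\log_2(1+\log_2(1+D/\tau))\rceil$. The *type* of a route is the least class of its clients.

Suppose a route $P$ contains $v$ and ends at $t$. Its part after $v$ has length at most $D-\rho_v$, so $\rho_t\ge2\rho_v-D$ and $\mathrm{reg}(P)\le2(D-\rho_v)$. Hence a route of type $i$ has regret less than $2^{i+2}\tau$.

A client $v$ of class $j$ lies only on routes whose type is in $\{0,\dots,j\}$. This set is a disjoint union of at most $h+1$ dyadic intervals. Assign $v$ to one of these intervals, $I$, such that the routes through $v$ with type in $I$ have total weight at least $1/(h+1)$. Let $U_I$ be the set of clients assigned to $I$, and let $x(I)$ be the total weight of all routes with type in $I$.

For each $I$, apply Lemma 10 to $U_I$ with $R=2^{\max I}\tau$. The routes with type in $I$ have regret at most $4R$. With their weights multiplied by $h+1$, they cover $U_I$ fractionally. So we obtain at most $9(h+1)\,x(I)$ paths. Each ends at a client $t$ of class at least $\max I$, and therefore has length at most $\rho_t+R\le D+\tau$.

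Each type lies in $h+1$ dyadic intervals. The total number of paths is thus at most
$$9(h+1)^2\sum_Px_P=O\big((h+1)^2\big)\cdot\mathrm{LP}.$$

For integer instances take $\tau=1/2$. Then every path has length at most $D$, and $h=O(\log\log D)$. For the second statement take $\tau=\varepsilon D$, so that $h=O(\log\log(1/\varepsilon))$. ∎

## 8. Open questions

Two quantitative gaps remain. We do not know whether an $o(\log n)$-approximation is NP-hard, although Theorem 2 rules out such a guarantee relative to the configuration LP. We also do not know the correct exponent of $\log\log D$, which lies between 1 and 2.
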